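# Regularity of minimizers of the fractional length and of the fractional $k$-dimensional measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fractional length of Seguin, and its extension to $k$-dimensional surfaces by Mihaila and Seguin, depend on a parameter $\sigma\in(0,1)$. Here a regularity theory for their minimizers is developed in higher codimension, for $\sigma$ close to $1$. It is shown that minimizers satisfy a universal area bound and are embedded manifolds off a closed set of dimension at most $k-2+\eta$, with $\eta>0$ as small as desired. The associated Plateau problem has solutions, whose regular part is $C^{2,1/2}$ and has zero nonlocal mean curvature. Minimizers of the fractional length have no singular points, even at their endpoints, and the only minimizer joining two points is the line segment.

## 1. Introduction

### 1.1 Background

Caffarelli, Roquejoffre, and Savin [CRS] proved that minimizers of the fractional perimeter are bounded by $C^{1,\alpha}$ hypersurfaces outside a small closed set. As $\sigma\uparrow1$ the rescaled fractional perimeter $\Gamma$-converges to the classical one [ADM]. Caffarelli and Valdinoci [CV] obtained estimates that survive this limit, and deduced that minimizers are as regular as classical ones when $\sigma$ is near $1$. These regularity arguments rely on the comparison principle for hypersurfaces and on a monotonicity formula.

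Paroni, Podio-Guidugli, and Seguin [PPS] expressed the fractional perimeter through the segments that cross a hypersurface an odd number of times. Replacing segments by discs, Seguin [Seg] defined a fractional length $\mathrm{Len}_\sigma$ for curves in $\mathbb R^n$. Mihaila and Seguin [MS1] then treated $k$-dimensional surfaces $M$ in a bounded, open set $\Omega$. Up to a constant factor, their functional is
$$\mathrm{Meas}^k_\sigma(M,\Omega)=\int u_M(D)\,\chi_{\{\partial D\cap\Omega\ne\emptyset\}}\,r^{k-n-\sigma}\,dp\,d\Pi\,dr .\tag{1.1}$$
Here $D=D(p,\Pi,r)$ is the open $(n-k)$-dimensional disc with center $p$ and radius $r$ in the plane $p+\Pi$, and $u_M(D)\in\{0,1\}$ is the parity of the number of points of $M\cap D$. The case $k=1$ is $\mathrm{Len}_\sigma$.

For smooth $M$, the product of (1.1) with $1-\sigma$ converges to a multiple of $\mathcal H^k(M)$ [Seg, MS1]. The first variation defines a nonlocal mean-curvature vector [Seg, MS2]. Its derivation presupposes regularity; for curves, [Seg] assumes $C^{1,\alpha}$ with $\alpha>\sigma$. To our knowledge, no regularity has been established for minimizers when $n-k\ge2$.

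Other fractional masses in higher codimension were proposed by Cicalese et al. [CHKOP] and by Serra [Ser]. For the latter, Caselli, Freguglia, and Picenni [CFP1, CFP2] proved $\Gamma$-convergence in codimension two, as well as partial regularity of the maps that define the mass of a prescribed surface. Those results do not concern (1.1).

### 1.2 Results and method

Throughout, $k\ge1$ and $m:=n-k\ge2$. Surfaces are rectifiable sets of finite measure, with boundaries taken modulo $2$. Given $\alpha,\eta\in(0,1)$, we find $\sigma_0=\sigma_0(n,\alpha,\eta)<1$ such that the following hold for all $\sigma\in[\sigma_0,1)$.

1. Every local minimizer of (1.1) obeys a universal interior area bound. Away from its boundary it is an embedded $C^{1,\alpha}$ manifold, except on a closed set of Minkowski dimension at most $k-2+\eta$. The estimates are independent of $\sigma$ (Theorem 4.4).
2. Every closed $C^1$ boundary spans a minimizer. The regular part of each such minimizer is $C^{2,1/2}$, and its nonlocal mean curvature vanishes at every point (Theorems 5.3 and 6.2).
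3. Every minimizer of the fractional length with prescribed endpoints is an embedded curve that is $C^{1,\alpha}$ up to the endpoints. Between two points, the segment is the unique minimizer (Theorem 5.4).

The number $k-2$ is Federer's bound for area minimizers modulo $2$ [F2]. The threshold $\sigma_0$ is not explicit, and nothing is claimed for smaller $\sigma$.

No comparison principle or monotonicity formula is known for (1.1). Parity also permits cancellation (compare [OPP]), so the energy does not control the area. We therefore replace the contribution of the discs of radius less than $\delta$ by classical area, and prove estimates that are independent of $\delta$. The key observation, Lemma 2.2, is that on a nearly flat graph the discs of a given radius measure area up to an error *quadratic* in the flatness. The area bound is obtained together with the regularity, by induction from small scales to large ones.

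The idea of a limiting argument comes from [CV]. The blow-up technique follows White [W3] and Simon [Sim].

Section 2 studies discs of a fixed radius, and Section 3 introduces the truncated functional. Interior regularity is proved in Section 4. Section 5 treats Plateau's problem and curves, and Section 6 treats the Euler–Lagrange equation. The Appendix contains two computations needed there.

## 2. Sets of discs

In this section (1.1) is decomposed according to the radius of the discs, and each piece is compared with area. Constants depend only on $n,\alpha,\eta$ unless stated otherwise. We set
$$s:=1-\sigma,\qquad dr^s:=s\,r^{s-1}dr .$$
We assume $s\le s_0$, where $s_0\le\frac14(1-\alpha)$ will be decreased finitely many times.

A *$k$-chain* is a countably $k$-rectifiable set $M$ of finite mass $|M|:=\mathcal H^k(M)$, regarded as a flat chain modulo $2$. Addition is symmetric difference. Limits of chains may have only locally finite mass. The letter $T$ denotes a $(k+1)$-chain. We write $M_j\to M$ in $U$ if, for each ball $B\Subset U$, one has $M_j+M=\partial T_j$ in $B$ with $|T_j|\to0$.

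We use the standard theory of these chains [Fl; F1, 4.2.26; W1], including slicing, the deformation theorem, and the following facts.

- A sequence with locally bounded mass and fixed boundary in $U$ has a convergent subsequence, and mass is lower semicontinuous.
- Every $k$-cycle $Z$ bounds a chain $T$ with $|T|\le C|Z|^{1+1/k}$.
- The interior singular set of an area-minimizing $k$-chain is empty if $k=1$, and has Hausdorff dimension at most $k-2$ otherwise [F2].

Let $dL$ be the invariant measure on affine $m$-planes for which $\int\#(M\cap L)\,dL=|M|$. If $\Pi_L$ is the direction of $L$, the area formula gives
$$\int\sum_{z\in M\cap L}g(z,\Pi_L)\,dL=c_0\int_M\int g(z,\Pi)\,[T_zM,\Pi]\,d\Pi\,d\mathcal H^k(z),\tag{2.1}$$
where $[P,\Pi]$ is the Jacobian of the orthogonal projection of $P$ to $\Pi^\perp$.

Define a measure $\nu_r$ on discs of radius $r$ as follows. Choose $L$ according to $dL$, and then the center according to $\mathcal H^m|_L$ divided by the volume of an $m$-ball of radius $r$. Then $\int\#(M\cap D)\,d\nu_r=|M|$. Set
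$$V_r(M):=\int u_M\,d\nu_r=\int v_r(M\cap L)\,dL .$$
Thus $v_r(X)$ is the normalized measure of the balls of radius $r$ in $L$ that contain an odd number of points of $X$. Clearly
$$V_r(M)\le|M|,\qquad |V_r(M)-V_r(N)|\le V_r(M+N),\qquad V_r(\lambda M)=\lambda^kV_{r/\lambda}(M).$$

**Lemma 2.1.** *If $\gamma$ is a $1$-chain in $L$, then $v_r(\partial\gamma)\le C|\gamma|/r$. Moreover, $V_r(\partial T)\le C_0|T|/r$.*

*Proof.* Almost every ball containing an odd number of points of $\partial\gamma$ has a boundary that meets $\gamma$. The centers of such balls have measure at most $Cr^{m-1}|\gamma|$. For the second claim, take $\gamma=T\cap L$ and use the coarea inequality $\int|T\cap L|\,dL\le C|T|$. ∎

Hence, for chains $M$ and $N$ with the same boundary, the integral
$$E(N;M):=\int_0^\infty\big[V_r(N)-V_r(M)\big]\,dr^s$$
converges absolutely. If $M+N=\partial T$ with $T$ compactly supported in $\Omega$, then $u_M=u_N$ for almost every disc whose boundary misses $\Omega$. In that case
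$$(1-\sigma)\big[\mathrm{Meas}^k_\sigma(N,\Omega)-\mathrm{Meas}^k_\sigma(M,\Omega)\big]=c\,E(N;M).\tag{2.2}$$
We call $M$ *$\sigma$-minimizing in $U$* if $E(M+\partial T;M)\ge0$ whenever $T$ is compactly supported in $U$ and $\partial T$ has finite mass.

**Lemma 2.2.** *Let $Q\subset\mathbb R^k$ be a compact, convex set containing $0$, let $0<\beta\le1$, and let $A\rho^\beta\le1$. Suppose that $w,w':Q\to\mathbb R^m$ satisfy $w(0)=0$, $Dw(0)=0$, and*
$$[Dw]_\beta,\ [Dw']_\beta\le A,\qquad |w'-w|\le A\rho^{1+\beta},\qquad |Dw'-Dw|\le A\rho^\beta .$$
*Suppose also that $w'-w$ is supported in the interior of $Q$ and in $\{|x|\le\rho\}$. Then the graphs $M,M'$ satisfy $M+M'=\partial T$ with $|T|\le CA\rho^{k+1+\beta}$, and $\Delta_r:=V_r(M')-V_r(M)$ satisfies*
$$\big|\Delta_r-(|M'|-|M|)\big|\le CA^2\rho^kr^{2\beta}\quad\text{if }r\le\rho,\tag{2.3}$$
$$|\Delta_r|\le CA^2\rho^{k+1+\beta}r^{\beta-1}\quad\text{if }r\ge\rho.\tag{2.4}$$

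*Proof.* Take for $T$ the chain swept out by linear interpolation between $w$ and $w'$. It lies in $B_{3\rho}$ and has the stated mass. Only discs meeting $B_{3\rho}$ distinguish $M$ from $M'$.

For a $k$-plane $P$, let $\mathcal G(P,\tau)$ be the set of $\Pi$ containing a unit vector within $\tau$ of $P$. This set lies within $C\tau$ of the proper algebraic set $\{\Pi:\Pi\cap P\ne\{0\}\}$. Its measure is therefore at most $C\tau$, and $[P,\Pi]\le C\tau$ on it.

Let $r\le\rho$. The quantity $\#(M\cap D)-u_M(D)$ is nonnegative, and vanishes unless $D$ meets $M$ at least twice. If $D$ contains $z\in M$ and a second point of $M$, then $\Pi\in\mathcal G(T_zM,CAr^\beta)$. By (2.1), the integral of this quantity over the discs meeting $B_{3\rho}$ is at most
$$C|M\cap B_{5\rho}|\,(Ar^\beta)^2\le CA^2\rho^kr^{2\beta}.$$
The same is true of $M'$, and (2.3) follows.

Now let $r\ge\rho$. The relevant discs lie in $B_{5r}$, where all chords of $M$ and of $M'$ have slope at most $\tau:=6Ar^\beta$. If $\Pi_L\notin\mathcal G(\mathbb R^k,\tau)$, then $L$ meets each of $M\cap B_{5r}$ and $M'\cap B_{5r}$ at most once. For almost every $L$, the set $(M+M')\cap L=\partial(T\cap L)$ has an even number of points. So either the two intersections agree, or they are single points $z,z'\in B_{3\rho}$. In the second case $u_{M'}-u_M=\chi_D(z')-\chi_D(z)$ for the discs $D\subset L$ of radius $r$, and this integrates to zero. Such planes thus contribute nothing to $\Delta_r$.

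By Lemma 2.1 and the coarea inequality for each fixed $\Pi$, the remaining planes contribute at most $C\tau|T|/r$. This is (2.4). ∎

## 3. A truncated fractional measure

In this section we introduce the approximating problems and study their limits as $s\to0$. For $0<\delta\le1$ set
$$J(M):=\delta^s|M|+\int_\delta^1V_r(M)\,dr^s .$$
This functional is subadditive, and $J(M)\le|M|$. With $\Lambda:=2C_0+1$, let $\mathcal M(s,\delta,U)$ consist of the chains satisfying
$$J(M)\le J(M+\partial T)+\Lambda s|T|\quad\text{for all $T$ compactly supported in }U.\tag{3.1}$$
Let $\mathcal M_0(s,\delta,U)$ be the subclass for which $\partial M=0$ in $U$.

We will also use the following functional. For a fixed chain $N$, and $M$ with the same boundary, set
$$G_\delta(M):=\delta^s|M|+\int_\delta^\infty\big[V_r(M)-V_r(N)\big]\,dr^s .$$
Notice that
$$G_\delta(M)\ge E(M;N),\qquad G_\delta(N)=\delta^s|N|.\tag{3.2}$$
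By Lemma 2.1, adding $\partial T$ to $M$ changes the contribution of the radii $r>1$ by at most $2C_0s|T|$.

**Lemma 3.1.**

(a) *If $M\in\mathcal M(s,\delta,U)$ and $0<\lambda\le1$, then $(M-x)/\lambda\in\mathcal M\big(s,\min\{1,\delta/\lambda\},(U-x)/\lambda\big)$.*

(b) *If $N$ is $\sigma$-minimizing in $U$ and $B\Subset U$ is a ball, there are $M_\delta\in\mathcal M(s,\delta,B)$ with $\partial M_\delta=\partial N$ and $M_\delta\to N$ as $\delta\to0$.*

*Proof.* (a) If $\lambda\ge\delta$, rescale (3.1) and estimate the radii between $1$ and $1/\lambda$ by Lemma 2.1. The constant $\Lambda$ is replaced by
$$\Lambda\lambda^{1-s}+C_0\frac{1-\lambda^{1-s}}{1-s}\le\Lambda .$$
Once $\delta=1$, the functional $J$ is the mass, and further rescaling only decreases the constant.

(b) Let $\mathrm{Fill}(Z):=\inf\{|T|:\partial T=Z\}$. Minimize $G_\delta(M)+s\,\mathrm{Fill}(M+N)$ over all $M$ such that $M+N$ is a cycle in $\bar B$. Since $G_\delta\ge0$ by (3.2), the filling term is bounded along a minimizing sequence. By Lemma 2.1 the integral in $G_\delta$ is then bounded, and hence so is the mass. That integral is continuous under convergence, so a minimizer $M_\delta$ exists. It satisfies (3.1), and $s\,\mathrm{Fill}(M_\delta+N)\le\delta^s|N|\to0$. ∎

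Measure flatness by
$$a_M(x,r):=\inf\big\{r^{-k-1}|T|\ :\ M+P=\partial T\text{ in }B(x,r)\big\},$$
where $P$ may be any affine $k$-plane or the empty set. By compactness, $a_M(x,r)$ is lower semicontinuous under convergence of $M$ and $r$.

Call $M$ *regular in $B(x,r)$* if, in this ball, it is empty or coincides with the graph of a function $w$ defined on a $k$-plane and satisfying
$$|Dw|\le1,\qquad r^\alpha[Dw]_\alpha\le1 .$$
Let $R_M(x)$ be the supremum of the radii of such balls contained in the domain under consideration, or $0$ if there are none. The function $R_M$ is $1$-Lipschitz.

The Arzelà–Ascoli theorem gives two facts. If $M_j\to M$, then $R_M\ge\limsup R_{M_j}$. Where $R_{M_j}$ is bounded below, the convergence is in $C^1$ and has multiplicity one.

The next lemma is classical and applies in particular to area minimizers. For its first part, compare Morgan [Mor].

**Lemma 3.2.** *There are constants $K_0$ and $\varepsilon_0>0$ with the following properties.*

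(a) *If $M\in\mathcal M_0(s,1,B_2)$, then $|M\cap B_1|\le K_0$.*

(b) *If $M\in\mathcal M_0(s,1,B_1)$ and $a_M(0,1)\le\varepsilon_0$, then $M$ is regular in $B_{1/4}$.*

*Proof.* (a) Put $\mu(t):=|M\cap B_t|$. For almost every $t\in(1,2)$, the cycle $\partial(M\cap B_t)$ has mass at most $\mu'(t)$. Deform it onto a grid of size $\ell\le1$ and fill it within the grid. Modulo $2$, each of the $C\ell^{-n}$ faces is used at most once. After projection onto $\bar B_t$ we obtain a filling $Y$ with $|Y|\le C(\ell\mu'(t)+\ell^{-m})$.

Use the cone over $(M\cap B_t)+Y$ in (3.1). If $\Lambda s\le1/2$, this gives $\mu(t)\le3|Y|$. If $\mu(1)$ is large, choosing $\ell=C\mu(t)^{-1/m}$ yields $\mu'\ge c\mu^{1+1/m}$ on $(1,2)$. Integrating this inequality bounds $\mu(1)$.

(b) Otherwise there are counterexamples $M_j$ with $s_j\to0$ and $M_j\to P$ in $B_1$, where $P$ is a plane or empty. Write $M_j+P=\partial T_j$ and test (3.1) with $T_j\cap B_t$. For suitable $t$ this shows that the mass measures of $M_j$ converge to that of $P$. Testing with flows of vector fields shows that $M_j$ has generalized mean curvature at most $\Lambda s_j$. The monotonicity formula and Allard's theorem [All] then give $C^{1,\alpha}$ convergence to $P$ in $B_{1/2}$, a contradiction. ∎

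**Lemma 3.3.** *Let $s_j\to0$, and let $M_j\in\mathcal M(s_j,\delta_j,B_R)$ have locally bounded mass and a fixed boundary in $B_R$. Then a subsequence converges to a chain $N$ that is area-minimizing in $B_R$.*

*Proof.* Pass to a subsequence with $M_j\to N$ and with convergent mass measures. Let $T$ be compactly supported in $B_R$. Choose $t<R$ such that $\operatorname{spt}T\subset B_t$, the limit measure does not charge $\partial B_t$, and
$$\partial(T_j\cap B_t)=(M_j+N)\cap B_t+S_j,\qquad\sum_j\big(|T_j|+|S_j|\big)<\infty ,$$
where $S_j$ is the slice of $T_j$ by $\partial B_t$. Write $M_j=A_j+A_j'$ with $A_j=M_j\cap B_t$. Testing (3.1) with $T+(T_j\cap B_t)$ gives
$$J(M_j)\le J(A_j')+|(N+\partial T)\cap B_t|+o(1).$$
A disc meeting both $A_j$ and $A_j'$ meets $A_j\setminus B_{t-2r}$. Therefore, for every small $\tau$,
$$J(A_j)+J(A_j')-J(M_j)\le2|A_j\setminus B_{t-2\tau}|+2(1-\tau^{s_j})|A_j| .$$
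It follows that $\limsup J(A_j)\le|(N+\partial T)\cap B_t|$. It remains to prove
$$\liminf J(A_j)\ge|N\cap B_t|.\tag{3.3}$$

For almost every $L$ we have $|T_j\cap L|\to0$, and the sets $X_j:=A_j\cap L$ and $X:=N\cap B_t\cap L$ are finite. Put
$$e_j:=\delta_j^{s_j}\#X_j+\int_{\delta_j}^1v_r(X_j)\,dr^{s_j}.$$
Consider a subsequence along which $\#X_j\le q$ and the points of $X_j$ converge. Each point of $X$ is the limit of an odd number of them. Fix $\theta\in(0,1)$, and fix $\tau$ small compared with the distances between distinct limit points.

Call $r<\tau$ good if no distance between points of $X_j$ lies in $[\theta r,2r]$. For good $r$, the set $X_j$ splits into clusters of diameter less than $\theta r$ that are more than $2r$ apart. For large $j$, at least $\#X$ clusters have odd cardinality. Hence $v_r(X_j)\ge(1-\theta)^m\#X$. The other radii in $(0,1)$ have $dr^{s_j}$-measure at most
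$$1-\tau^{s_j}+s_jq^2\log(2/\theta)\to0 .$$
Thus $\liminf e_j\ge\#X$ along this subsequence.

Consequently, for each $\varepsilon>0$, the whole sequence satisfies $\liminf(e_j+\varepsilon\#X_j)\ge\#X$. Fatou's lemma gives $\liminf J(A_j)+\varepsilon\sup_j|A_j|\ge|N\cap B_t|$, which proves (3.3). ∎

## 4. Interior regularity

In this section we obtain estimates that are independent of $\delta$, and pass them to $\sigma$-minimizers. We use the following point selection. Let $f>0$ be $1$-Lipschitz on $\bar B_{1/4}$, and let $x$ maximize $(\frac14-|x|)/f(x)$. Then
$$f(x)\le f(0),\qquad f\ge\tfrac12f(x)\ \text{ on }\ B\Big(x,\frac{f(x)}{8f(0)}\Big)\subset B_{1/4}.\tag{4.1}$$

**Lemma 4.1.** *Let $s_j\to0$. Suppose that $M_j\in\mathcal M(s_j,\delta_j,B_{10})$ coincides in $B_{10}$ with the graph of a function $w_j$ over $\mathbb R^k$ or, when $k=1$, over a closed half-line. If $[Dw_j]_\alpha$ is bounded and $Dw_j\to0$ uniformly, then*
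$$\sup_{z,z'\in M_j\cap B_5}\frac{|T_zM_j-T_{z'}M_j|}{|z-z'|^\alpha}\to0 .$$

*Proof.* Suppose the quotient is at least $c>0$ at $z_j,z_j'$. Then $\rho_j:=|z_j-z_j'|\to0$. Move $z_j$ to the origin and rotate so that the tangent plane there is $\mathbb R^k$. Call the new graph function $w_j$ again. The functions
$$v_j(x):=\rho_j^{-1-\alpha}w_j(\rho_jx)$$
converge subsequentially in $C^1_{\rm loc}$ to a function $v$ on $\mathbb R^k$ or on a half-line. We have $[Dv]_\alpha<\infty$, $Dv(0)=0$, and $Dv\not\equiv0$.

Let $\varphi$ be smooth and compactly supported in the interior of the domain of $v$, with support in $\{|x|\le\ell\}$. Let $M_j'$ be obtained by replacing $w_j$ with $w_j+\rho_j^{1+\alpha}\varphi(\cdot/\rho_j)$. Put $\rho=\ell\rho_j$ and $\tau=\max\{\delta_j,\rho\}$, and drop the index $j$ for the moment.

The bounds (2.3) and (2.4) hold with $\beta=\alpha$ for all $r\le1$, with constants depending on $\varphi$. Indeed, for $r$ below a fixed constant only the graphical part of $M$ is involved, and for the remaining $r$ the bound (2.4) follows from Lemma 2.1. Inserting them in (3.1) gives
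$$0\le\tau^s\big(|M'|-|M|\big)+Cs\rho^{k+2\alpha+s}+Cs\rho^{k+1+\alpha}\tau^{\alpha+s-1}.$$
Since $\tau\ge\rho$, we obtain
$$|M_j'|-|M_j|\ge-Cs_j\rho_j^{k+2\alpha}.$$
Divide by $\rho_j^{k+2\alpha}$ and expand the area integrand. In the limit,
$$\int\big(|Dv+D\varphi|^2-|Dv|^2\big)\ge0 .$$
So $v$ is harmonic. Its gradient grows sublinearly and is therefore constant; on a half-line this is immediate. This contradicts $Dv(0)=0$ and $Dv\not\equiv0$. ∎

**Proposition 4.2.** *For every $K$ there are $s_1,c>0$ such that the following holds. Let $M\in\mathcal M_0(s,\delta,B_1)$ with $s\le s_1$. Suppose that*
$$|M\cap B(y,r)|\le Kr^k\ \text{ whenever }B(y,r)\subset B_1,\qquad a_M(0,1)\le2^{-k-1}\varepsilon_0 .$$
*Then $R_M(0)\ge c$.*

*Proof. Step 1: flatness persists.* An area minimizer $N$ with $a_N(0,1)\le\varepsilon_0$ is regular in $B_{1/4}$ by Lemma 3.2(b). Hence $a_N(0,\theta)\le C\theta^\alpha\le\varepsilon_0/2$ for a fixed small $\theta$. By Lemma 3.3 and compactness, if $s_1$ is small then
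$$a_M(0,1)\le\varepsilon_0\ \Longrightarrow\ a_M(0,\theta)\le\varepsilon_0$$
for every $M\in\mathcal M_0(s,\delta,B_1)$ with $|M\cap B_1|\le K$.

Under our hypotheses, $a_M(y,1/2)\le\varepsilon_0$ for $y\in\bar B_{1/4}$. Iterating with Lemma 3.1(a) gives
$$a_M(y,\theta^i/2)\le\varepsilon_0\quad\text{for all }i\ge0 .\tag{4.2}$$
When $\theta^i/2\le\delta$, Lemma 3.2(b) applies after rescaling. Thus $R_M>0$ on $\bar B_{1/4}$.

*Step 2: blow-up.* If the proposition fails, there are such $M_j$ with $s_j\to0$ and $R_{M_j}(0)\to0$. Apply (4.1) to $R_{M_j}$ and rescale about the selected point. The new chains, still called $M_j$, satisfy $R_{M_j}(0)=1$, and $R_{M_j}\ge1/2$ on balls exhausting $\mathbb R^n$.

By Lemma 3.3, a subsequence converges to an entire area minimizer $N$. The convergence is in $C^1_{\rm loc}$ with multiplicity one. By (4.2), $a_N(0,r)\le\varepsilon_0$ for arbitrarily large $r$. So $N$ is regular in arbitrarily large balls about $0$, and is therefore a plane or empty.

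If $N$ misses $\bar B_3$, then $M_j$ misses $B_2$ for large $j$. Otherwise Lemma 4.1 shows that the graphs $M_j$ converge to $N$ in $C^{1,\alpha}$ within $B_5$. In either case $M_j$ is eventually regular in $B_2$, contradicting $R_{M_j}(0)=1$. ∎

The area hypothesis is now removed, by applying Proposition 4.2 below the first scale at which that hypothesis fails.

**Proposition 4.3.** *Let $K:=K_0+1$. There is $c>0$ such that every $M\in\mathcal M_0(s,\delta,B_1)$ satisfies $|M\cap B(y,r)|\le Kr^k$ whenever $B(y,r)\subset B_c$.*

*Proof.* Let $f(x)$ be the largest $t$ such that $B(x,t)\subset B_1$ and the bound holds for all balls contained in $B(x,t)$. This function is $1$-Lipschitz. It is positive by Lemmas 3.1(a) and 3.2(a).

If no $s_0$ and $c$ work, (4.1) and rescaling produce chains $M_j$ with $s_j\to0$, $f_j(0)=1$, and $f_j\ge1/2$ on balls exhausting $\mathbb R^n$. Their masses are locally bounded. Along a subsequence, $M_j$ converges to an entire area minimizer $N$, and the mass measures converge to a measure $\mu$.

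Let $x$ be a point outside the singular set of $N$. Then $a_N(x,t)$ is small for small $t$, so Proposition 4.2 applies to $M_j$ in $B(x,t)$. The convergence near $x$ is thus $C^1$ with multiplicity one, and $\mu=\mathcal H^k|_N$ off the singular set. The singular set is $\mathcal H^k$-null, and $\mu(B(y,r))\le Kr^k$ for $r\le1/2$. Hence it is also $\mu$-null, and $\mu=\mathcal H^k|_N$ everywhere.

Since $f_j(0)=1$, some ball $B(y_j,r_j)\subset B_2$ has mass greater than $Kr_j^k$. Necessarily $r_j\ge1/2$. In the limit, $|N\cap\bar B(y,r)|\ge Kr^k$ for some $r\ge1/2$. This contradicts Lemma 3.2(a) for $N$. ∎

**Theorem 4.4.** *Let $\alpha,\eta\in(0,1)$. There are $s_0,\varepsilon,C>0$, depending only on $n,\alpha,\eta$, with the following property. Let $1-\sigma=s\le s_0$. Suppose either that $M$ is $\sigma$-minimizing and has no boundary in $B_3$, or that $M\in\mathcal M_0(s,\delta,B_2)$. Then:*

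1. *$\mathcal H^k(M\cap B_1)\le C$.*
2. *If $a_M(0,1)\le\varepsilon$, then $R_M(0)\ge1/C$.*
3. *If $k=1$, then $R_M\ge1/C$ on $B_1$. If $k\ge2$, then*
$$\mathcal H^n\big(\{x\in B_1:R_M(x)<t\}\big)\le Ct^{\,m+2-\eta}\quad\text{for all }t>0 .$$
4. *Any sequence of such chains with $s\to0$ has a subsequence converging in $B_2$ to an area minimizer. The convergence is $C^1$ away from the singular set of the limit.*

*In particular, $\operatorname{spt}M\cap B_1$ is an embedded $C^{1,\alpha}$ manifold outside the relatively closed set $\{R_M=0\}$. This set is empty if $k=1$, and has upper Minkowski dimension at most $k-2+\eta$ if $k\ge2$.*

*Proof.* First let $M\in\mathcal M_0(s,\delta,B_2)$. Item 1 follows from Proposition 4.3 by covering. After rescaling, it bounds the mass ratios of all balls in $B_1$, so Proposition 4.2 gives Item 2. Item 4 follows from these items and Lemma 3.3.

For Item 3, let $k\ge2$ and $d:=k-2+\eta$. We claim that, for suitable $c$ and $s_0$, there are balls $B(x_i,r_i)$ centered in $\bar B_1$ such that
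$$c\le r_i\le\tfrac14,\qquad\sum_ir_i^d\le1,\qquad R_M\ge c\ \text{ on }\ \bar B_1\setminus\bigcup_iB(x_i,r_i).$$
If not, take counterexamples $M_j$ with $s_j\to0$ and $c=1/j$, converging to an area minimizer $N$. The singular set of $N$ in $\bar B_1$ is compact and $\mathcal H^d$-null. It is therefore covered by finitely many balls with $r_i\le1/4$ and $\sum r_i^d\le1$. On the compact remainder of $\bar B_1$, Item 2 bounds $R_{M_j}$ below for large $j$. This is a contradiction. For $k=1$ the same argument needs no balls, and proves Item 3.

Apply the claim again in each of the balls, after rescaling. Continue, stopping at a ball once its radius is less than $t$. The final radii lie in $[ct,t)$, and their $d$-th powers sum to at most $1$. Outside these balls, $R_M\ge ct$. Thus $\{R_M<ct\}\cap B_1$ is covered by at most $(ct)^{-d}$ balls of radius $t$, which proves Item 3.

If $M$ is $\sigma$-minimizing in $B_3$, approximate it as in Lemma 3.1(b). Items 1–3 pass to the limit by lower semicontinuity of mass, upper semicontinuity of $R$, and Fatou's lemma. Item 4 follows by a diagonal argument. The final assertion holds because $R_M(x)\le\operatorname{dist}(x,\{R_M=0\})$. ∎

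## 5. Plateau's problem and the fractional length

In this section the boundary is prescribed. Let $\Gamma\subset\bar B_1$ be a compact $(k-1)$-dimensional $C^1$ manifold without boundary. When $k=1$, this means an even number of points. Let $\mathcal A(\Gamma)$ be the set of compactly supported chains with boundary $\Gamma$. We call $M\in\mathcal A(\Gamma)$ a *solution* if $E(N;M)\ge0$ for all $N\in\mathcal A(\Gamma)$. The threshold $s_0$ will not depend on $\Gamma$.

**Lemma 5.1.** *Let $R\ge1$, and let $M$ have compact support, with $\operatorname{spt}\partial M\subset\bar B_R$. Suppose that $M$ is $\sigma$-minimizing outside $\bar B_R$, or minimizes some $G_\delta$ under variations supported there. Then $\operatorname{spt}M\subset B_{2R}$.*

*Proof.* Otherwise, take counterexamples with $s_j\to0$, and divide each by the maximum of $|x|$ on its support. Both kinds of minimality are preserved, with a smaller $\delta$ in the second case. The rescaled chains lie in $\bar B_1$, have boundary in $\bar B_{1/2}$, and have points $x_j\to x\in\partial B_1$ in their supports.

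By Theorem 4.4(4), a subsequence converges near $x$ to an area minimizer supported in $\bar B_1$. By the maximum principle for stationary varifolds [W2], this limit vanishes near $x$. The convergence near $x$ is therefore $C^1$ to the empty set, which is impossible. ∎

A smooth penalty will be needed in Section 6. Let $\mathcal K$ be the set of discs with center in $B_5$ and radius in $(1,2)$, with the measure $d\nu:=d\nu_r\,dr^s$. Choose $\phi_i\in C^1_c(\mathcal K)$ dense in $L^1(\mathcal K)$, and $c_i>0$ with $2\sum c_i\|\phi_i\|_{L^1}\|\phi_i\|_{C^1}\le1/\Lambda$. For a fixed $N\in\mathcal A(\Gamma)$ set
$$\mathcal P(M):=\sum_ic_i\Big(\int\phi_i\,(u_M-u_N)\,d\nu\Big)^2 .$$
By Lemma 2.1, $|\mathcal P(M+\partial T)-\mathcal P(M)|\le s|T|$.

**Lemma 5.2.** *Each of $G_\delta$ and $G_\delta+\mathcal P$ has a minimizer $M_\delta$ among all chains with boundary $\Gamma$. These minimizers belong to $\mathcal M(s,\delta,\mathbb R^n)$, and their supports and masses are bounded independently of $\delta$.*

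*Proof.* Lemma 2.1 and the isoperimetric inequality give
$$V_r(M)-V_r(N)\ge-\min\big\{|N|,\ C|M+N|^{1+1/k}/r\big\}.\tag{5.1}$$
Hence $G_\delta(M)\ge\delta^s|M|-C(N)(1+|M|)^{2s}$, and minimizing sequences have bounded mass. Along a convergent subsequence, $u_{M_j}$ converges locally in $\nu_r$-measure. Thus $V_r$ is lower semicontinuous and $\mathcal P$ is continuous. Fatou's lemma, with the minorant (5.1), gives a minimizer. It satisfies (3.1).

At scale $\delta$ the minimizer has bounded generalized mean curvature away from $\Gamma$. The monotonicity formula and finiteness of mass show that its support is compact. Since $\mathcal P$ involves only discs in $B_7$, Lemma 5.1 places the support in $B_{14}$.

Take a Whitney covering of $B_{14}\setminus\Gamma$. It has at most $C(\Gamma)2^{i(k-1)}$ balls of radius comparable to $2^{-i}$. Each carries mass at most $C2^{-ik}$ by Theorem 4.4(1). Summing over $i$ bounds the mass. ∎

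**Theorem 5.3.** *If $1-\sigma\le s_0$, a solution exists. Every solution is supported in $B_2$, and has the regularity of Theorem 4.4 away from $\Gamma$. If $\Omega\supset B_2$ is bounded, open, and convex, the solutions are exactly the minimizers of $\mathrm{Meas}^k_\sigma(\cdot,\Omega)$ among the members of $\mathcal A(\Gamma)$ supported in $\Omega$.*

*Proof.* Let $M_\delta$ minimize $G_\delta$. Along a sequence $\delta\to0$ we have $M_\delta\to M\in\mathcal A(\Gamma)$. For any $N'\in\mathcal A(\Gamma)$,
$$\int_\delta^\infty\big[V_r(M_\delta)-V_r(N')\big]\,dr^s\le\delta^s|N'| .$$
The integrand converges pointwise, and is bounded by $C\min\{1,1/r\}$ uniformly in $\delta$. Hence $E(M;N')\le0$, and $M$ is a solution. The other claims follow from Lemma 5.1, Theorem 4.4, and (2.2). ∎

**Theorem 5.4.** *Let $k=1$ and $1-\sigma\le s_0$. Every solution is a compact, embedded, one-dimensional $C^{1,\alpha}$ manifold with boundary $\Gamma$. In particular, for $\Omega$ as in Theorem 5.3, $\mathrm{Len}_\sigma(\cdot,\Omega)$ attains its minimum among $C^1$ curves with endpoints $\Gamma$. If $\Gamma$ consists of two points, the segment joining them is the only solution.*

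*Proof.* Extend the definition of a regular ball by allowing graphs over closed half-lines. By Lemma 3.1(b), regularity at the endpoints follows once we prove
$$R_M(0)\ge c\quad\text{if }M\in\mathcal M(s,\delta,B_1)\text{ and }\partial M=\{0\}\text{ in }B_1.\tag{5.2}$$
For such $M$, Theorem 4.4 gives
$$R_M(x)\ge c|x|\ \text{ for }|x|\le\tfrac12,\qquad|M\cap B_t|\le Ct\ \text{ for }t\le\tfrac12.\tag{5.3}$$

*Step 1.* An entire length minimizer with boundary $\{0\}$ and linear mass growth is a ray. Indeed, it consists of finitely many lines and an odd number of rays from $0$. Among any three of its ends, two point in directions that are not opposite. Joining these two by a chord far from the origin would reduce the length.

*Step 2.* We show that $R_M(0)>0$. For $t<\delta$ we have $M/t\in\mathcal M(st/\delta,1,B_{1/t})$. By Lemma 3.3, Step 1, and (5.3), every sequence $t\to0$ has a subsequence along which $M/t$ converges to a ray, in $C^1$ away from $0$. So $M$ crosses each small annulus about $0$ in a single, almost radial arc. Near $0$ it is thus one arc of finite length and bounded curvature. Such an arc is $C^{1,1}$ up to its endpoint.

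*Step 3.* If (5.2) fails, take $s_j\to0$ and select points $x_j$ by (4.1). Divide the chains by $R_{M_j}(x_j)$. By (5.3), the images of the points $x_j$ stay bounded. By Lemma 3.3 and Step 1, the chains converge to a ray, locally in $C^1$ up to the endpoint. Lemma 4.1 improves this to $C^{1,\alpha}$ convergence. The chains are then eventually regular in the ball of radius $2$ about the image of $x_j$, a contradiction. This proves (5.2).

*Step 4.* Let $\Gamma=\{0,e_1\}$. Suppose that $s_j\to0$ and that $M_j$ are solutions other than the segment. They lie in $B_2$ and are uniformly regular. A subsequence converges in $C^1$ to a compact, locally straight curve with boundary $\Gamma$, which must be the segment. Thus $M_j$ is the graph of a function $w_j$ over $[0,1]$, with $Dw_j\to0$ uniformly and $A_j:=[Dw_j]_\alpha>0$.

Choose two points, at distance $\rho_j$, where the Hölder quotient is at least $A_j/2$. Then $A_j\rho_j^\alpha\to0$. Repeat the proof of Lemma 4.1 with
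$$v_j(x):=A_j^{-1}\rho_j^{-1-\alpha}w_j(\rho_jx)$$
and with the perturbations $A_j\rho_j^{1+\alpha}\varphi(\cdot/\rho_j)$. Since the whole curve is a graph, Lemma 2.2 now applies for every $r>0$. The inequality $E(M_j';M_j)\ge0$ gives
$$|M_j'|-|M_j|\ge-Cs_jA_j^2\rho_j^{1+2\alpha}.$$
So the limit $v$ is affine on its interval of definition. As before, $Dv(0)=0$ and $Dv\not\equiv0$, a contradiction. ∎

## 6. Variation of $\mathrm{Meas}^k_\sigma$ and nonlocal curvature

In this section we show that solutions are regular enough to satisfy the Euler–Lagrange equation pointwise. Only the case $\alpha=3/4$ of the preceding results is used.

Let $M$ be $C^1$ near $z$, with tangent plane $P$. For $\Pi$ transversal to $P$, let $\xi_\Pi$ be the projection of $\xi\in\mathbb R^n$ onto $\Pi$ along $P$. Define $\mathbf F_r(z)$ by
$$\mathbf F_r(z)\cdot\xi:=\frac{c_1}{r}\int\int_{\{\mathbf a\in\Pi:\,|\mathbf a|=1\}}\big(1-2u_M(D(z+r\mathbf a,\Pi,r))\big)\,[P,\Pi]\;\mathbf a\cdot\xi_\Pi\;d\mathbf a\,d\Pi ,\tag{6.1}$$
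where $c_1$ is $c_0$ divided by the volume of the unit $m$-ball. The disc is open, so $z$ itself is not counted. A weight $\psi(D)$ may be inserted in the integrand.

By Lemma A.1, $\mathbf F_r$ is the first variation of $V_r$. It is normal to $M$, is equivariant under rigid motions, vanishes for planes, and satisfies $|\mathbf F_r|\le C/r$. If $M$ is $C^2$ near $z$, then also $|\mathbf F_r|\le C(M)$ for small $r$, because the parity in (6.1) vanishes unless $\Pi\in\mathcal G(P,Cr)$.

The integral $\int_0^\infty\mathbf F_r\,r^{-\sigma}dr$ is a multiple of the nonlocal mean-curvature vector of [MS2]. For a curve with unit tangent $\mathbf t$ and $\Pi=\mathbf b^\perp$,
$$[P,\Pi]\,\mathbf a\cdot\xi_\Pi=-\operatorname{sgn}(\mathbf b\cdot\mathbf t)\ \xi\cdot(\mathbf b\wedge\mathbf a)\mathbf t ,$$
so this integral is a negative multiple of the vector $\boldsymbol\kappa_\sigma$ of [Seg].

Write $\bar{\mathbf F}_r$ for the $d\rho^s$-average of $\mathbf F_\rho$ over $[r,2r]$, and $\mathbf H$ for the classical mean-curvature vector. Suppose that, in $B(z,4r)$, two chains are graphs of $w,w'$ with bounded slope over a common tangent plane at $z$. Then Lemma A.2 gives
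$$\big|\bar{\mathbf F}_r[M](z)-\bar{\mathbf F}_r[M'](z)\big|\le\frac Cr\int_{|x|<4r}\frac{|w-w'|}{|x|^{k+1}}\,dx.\tag{6.2}$$

**Lemma 6.1.** *Suppose that, in $B_{10}$, the chain $M$ is the graph of a function $w$ with $|Dw|\le1$ and $\|D^2w\|_{C^{0,1/2}}\le K$. There are $c,C$, depending on $n$ and $K$, such that for $z,z'\in M\cap B_5$ with $h:=|z-z'|\le c$,*
$$|\bar{\mathbf F}_r(z)+\mathbf H(z)|\le Cr^{1/2}\quad\text{if }r\le c,\tag{6.3}$$
$$|\bar{\mathbf F}_r(z)-\bar{\mathbf F}_r(z')|\le Chr^{-1/2}\quad\text{if }r\le c,\tag{6.4}$$
$$|\bar{\mathbf F}_r(z)-\bar{\mathbf F}_r(z')|\le Ch(1+\Theta_r)\frac{\log(2+r)}{r}\quad\text{if }r\ge c.\tag{6.5}$$
*Here $\Theta_r$ is the supremum of $t^{-k}|M\cap B_t|+t^{1-k}|\partial M\cap B_t|$ over $1\le t\le C(1+r)$.*

*Proof.* Write $M$ near $z$ as the graph of a function $w$ over $T_zM$, with $z$ at the origin and $z'$ above $x'$. Let $g$ be a rigid motion with $|Dg-I|\le Ch$ that carries $z'$ to $z$ and $T_{z'}M$ to $T_zM$. Then $gM$ is locally the graph of a function $w'$, which differs by $O(h|x|^2)$ from
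$$w(x'+x)-w(x')-Dw(x')x .$$
Taylor's formula gives $|w'-w|\le Ch|x|^{3/2}$. Now (6.2) and equivariance yield (6.4). Rotating the vector $\bar{\mathbf F}_r$ costs only $Ch|\bar{\mathbf F}_r|\le Ch\min\{1,1/r\}$.

For (6.5), join $M$ to $gM$ by interpolating the graphs near $z$ and by the straight-line homotopy from the identity to $g$ farther out, with a cutoff in between. A point $y$ moves by at most $Ch(1+|y-z|)$. In Lemma A.2, let $S$ and $S'$ be the chains swept out by $M$ and $\partial M$. Each dyadic shell of radius between $c$ and $4r$ contributes at most $Ch(1+\Theta_r)/r$, and the inner region is estimated as before. This gives (6.5).

For (6.3), the estimate (6.2) allows us to replace $w$ by its quadratic Taylor polynomial $q$, at a cost of $Cr^{1/2}$. Let $\mathbf g$ be the value of $\bar{\mathbf F}_r+\mathbf H$ at the vertex of the graph of $q$. Set $\rho:=r^{1/2}$. Fix a unit normal vector $e$ and a bump function $\varphi$ of integral $1$, supported in the unit ball. For $0\le t\le\rho$, let $M_t$ be the graph of
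$$q+t\rho^2\varphi(\cdot/\rho)\,e .$$
Consider a point of $M_t$ above $\{|x|\le\rho\}$. After a rigid motion within $C\rho$ of the identity, $M_t$ is near this point the graph of a function of the form $q+O(\rho|x|^2)$. By (6.2), $\bar{\mathbf F}_r+\mathbf H=\mathbf g+O(\rho)$ at this point.

Let $\bar V_r$ be the corresponding average of $V$. Lemma A.1 gives
$$\frac d{dt}\big(\bar V_r(M_t)-|M_t|\big)=\rho^{k+2}\big(\mathbf g\cdot e+O(\rho)\big).$$
By (2.3) with $\beta=1$, the integral of the left-hand side over $[0,\rho]$ is $O(\rho^kr^2)=O(\rho^{k+4})$. Hence $|\mathbf g\cdot e|\le C\rho$. Since $\mathbf g$ is normal, (6.3) follows. ∎

**Theorem 6.2.** *There is $s_0(n)>0$ such that the following holds when $1-\sigma\le s_0$. Every solution $N$ is of class $C^{2,1/2}$ near each of its regular points $z\notin\Gamma$. At each such point,*
$$\int_0^\infty\mathbf F_r(z)\,r^{-\sigma}\,dr=\mathbf 0 ,$$
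*and the integral converges absolutely. For $k=1$, this says that $\boldsymbol\kappa_\sigma=\mathbf 0$ at every point of the curve other than its endpoints.*

*Proof. Step 1: approximation.* Let $M_\delta$ minimize $G_\delta+\mathcal P$, both terms being defined using $N$. By (3.2), $\mathcal P(M_\delta)\le\delta^s|N|\to0$. So every subsequential limit $M$ satisfies $u_M=u_N$ almost everywhere on $\mathcal K$.

For almost every $L$, the set $(M+N)\cap L$ is finite. If it had a point in $B_3$, moving a disc of $\mathcal K$ across that point alone would change the parity. Hence $M=N$ in $B_3$.

Fix a regular point $z_0\notin\Gamma$ of $N$. By Theorem 4.4(2), for small $\delta$ the chain $M_\delta$ is regular in a fixed ball $B(z_0,r_0)$ that is disjoint from $\Gamma$. Put $r_i:=2^i\delta$ and $m_i:=(2^s-1)r_i^s$. By Lemma A.1, in this ball $M_\delta$ is a weak solution of
$$\delta^s\mathbf H=\sum_{i\ge0}m_i\bar{\mathbf F}_{r_i}.\tag{6.6}$$
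Here the forces carry a weight $1+\psi$ coming from $\mathcal P$, with $\psi$ supported in $\mathcal K$ and $\|\psi\|_{C^1}\le1$. The bound (6.5) holds with this weight too, since the motion $g$ changes $\psi$ by $O(h)$.

For fixed $\delta$, the right-hand side of (6.6) is Hölder continuous. To see this, repeat the proofs of (6.4) and (6.5) for a $C^{1,3/4}$ graph. Now $|Dg-I|\le Ch^{3/4}$, and
$$|w'-w|\le C\min\{|x|^{7/4},\,h^{3/4}|x|\}.$$
The resulting modulus of continuity is $C_\delta h^{3/4}|\log h|$. By Schauder theory, $M_\delta$ is $C^{2,1/2}$ in the ball.

*Step 2: a uniform estimate.* Define $R'$ in the same way as $R_{M_\delta}$, adding the requirements $r|D^2w|\le1$ and $r^{3/2}[D^2w]_{1/2}\le1$. It suffices to bound $R'(z_0)$ below as $\delta\to0$.

If this is impossible, select points near $z_0$ by (4.1), and rescale by the values $\lambda\to0$ of $R'$ at those points. We obtain chains with $R'(0)=1$, and $R'\ge1/2$ on expanding balls. They meet $B_2$, since $R'(0)=1$. In $B_{10}$, after a rotation, they are graphs with $\|D^2w\|_{C^{0,1/2}}\le C(n)$. The uniform $C^{1,3/4}$ bound before rescaling gives $Dw\to0$. By interpolation, $D^2w\to0$ uniformly.

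Equation (6.6) continues to hold, with $\delta/\lambda$ in place of $\delta$. The weight $\psi$ now involves only radii greater than $1/\lambda$. We have $\Theta_r\le C(n)$ for $r\le cr_0/\lambda$. By Lemma 5.2, $\Theta_r$ is bounded independently of $\delta$ and $\lambda$ for all $r$.

Let $z,z'$ be points of the graph in $B_5$ with $h=|z-z'|\le c$. Let $\tau$ be the least $r_i$ that is at least $h$. Rewrite (6.6) as
$$\tau^s\mathbf H=\sum_{r_i<\tau}m_i\big(\bar{\mathbf F}_{r_i}+\mathbf H\big)+\sum_{r_i\ge\tau}m_i\bar{\mathbf F}_{r_i}.$$
Recall that $m_i\le Csr_i^s$ and $s\le1/4$. By (6.3), the first sum is at most $Csh^{1/2+s}$ in norm. By (6.4) and (6.5), the values of the second sum at $z$ and $z'$ differ by at most
$$Csh\tau^{s-1/2}+\big(Cs+o(1)\big)h .$$
The term $o(1)$ accounts for the radii beyond $cr_0/\lambda$. Dividing by $\tau^s$, and using $D^2w\to0$ for $h>c$, gives
$$[\mathbf H]_{1/2}\le C(n)s+o(1)\quad\text{in }B_5 .$$
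The Schauder estimate for the prescribed mean-curvature system then gives $[D^2w]_{1/2}\le C(n)s+o(1)$ on the part of the graph in $B_4$. For $s\le s_0(n)$ this implies $R'(0)\ge2$, a contradiction. Thus $N$ is $C^{2,1/2}$ near $z_0$.

*Step 3: the equation.* Along a $C^2$ variation supported near $z_0$, we have $|\mathbf F_r|\le C\min\{1,1/r\}$ uniformly. Lemma A.1 and dominated convergence show that $\int_0^\infty\mathbf F_r\,dr^s$ vanishes almost everywhere on $N$ near $z_0$. This function is continuous by Lemma 6.1, so it vanishes everywhere near $z_0$. ∎

## Appendix: two computations with discs

The first lemma is the first variation formula of [Seg, MS2], stated for discs of a single radius and under a local regularity assumption.

**Lemma A.1.** *Let $M$ be a $C^1$ manifold near the support of $\xi\in C^1_c(\mathbb R^n,\mathbb R^n)$. Let $M_t:=(\mathrm{id}+t\xi)(M)$, and let $\xi_t$ be the velocity on $M_t$. For small $t$,*
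$$V_r(M_t)-V_r(M)=\int_0^t\int_{M_\tau}\mathbf F_r\cdot\xi_\tau\,d\mathcal H^k\,d\tau .$$
*The same formula holds with a bounded, continuous weight on the discs.*

*Proof.* Fix $\Pi$. A moving point $z\in M_\tau$ lies on $\partial D(p,\Pi,r)$ exactly when $p=z+r\mathbf a$ for some unit vector $\mathbf a\in\Pi$. The map $(\tau,z,\mathbf a)\mapsto z+r\mathbf a$ is a $C^1$ map between $n$-manifolds, with Jacobian
$$r^{m-1}[T_zM_\tau,\Pi]\,|\mathbf a\cdot(\xi_\tau)_\Pi| .$$
By Sard's theorem, almost every disc undergoes finitely many such crossings, all of them transversal.

For almost every $(\tau,z,\Pi,\mathbf a)$, the plane $z+\Pi$ meets $M_\tau$ transversally in a locally finite set. Since $m\ge2$, the sphere $\partial D$ also contains no other point of this set. By the area formula, these properties hold at every crossing of almost every disc.

The homotopy formula shows that the parity changes only at the crossings. The intersection point moves within the plane with velocity $(\xi_\tau)_\Pi$, so it enters the disc when $\mathbf a\cdot(\xi_\tau)_\Pi>0$. The jump in parity is therefore
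$$\big(1-2u_{M_\tau}(D)\big)\operatorname{sgn}\big(\mathbf a\cdot(\xi_\tau)_\Pi\big).$$
Sum the jumps and apply the area formula. ∎

**Lemma A.2.** *Let $M$ and $M'$ be $C^1$ near $0$, with the same tangent plane $P$ at $0$. Suppose that $M+M'=\partial S+S'$ in $B_{4r}$, where $S'$ vanishes near $0$ and $\operatorname{dist}(y,P)=o(|y|)$ for $y\in S$. Then*
$$\big|\bar{\mathbf F}_r[M](0)-\bar{\mathbf F}_r[M'](0)\big|\le\frac Cr\Big(\int_{S\cap B_{4r}}\frac{d\mathcal H^{k+1}}{|y|^{k+1}}+\int_{S'\cap B_{4r}}\frac{d\mathcal H^k}{|y|^k}\Big).$$

*Proof.* Choose $\Pi$, $\mathbf a$, and $\rho\in[r,2r]$ at random, and let $D=D(\rho\mathbf a,\Pi,\rho)$. Almost every $\Pi$ is transversal to $P$, and so misses $S$ in a punctured neighborhood of $0$. Slicing by $\Pi$ away from $0$ shows that, almost surely, $u_M(D)=u_{M'}(D)$ unless $\partial D\setminus\{0\}$ meets $S$ or $D$ meets $S'$. Since $[P,\Pi]\,|\xi_\Pi|\le C|\xi|$, it suffices to bound the probabilities of these two events.

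The mean of the measures $\mathcal H^{m-1}|_{\partial D}$ is invariant under rotations. The points of $\partial D$ at angle $\theta$ from $0$, as seen from the center, have norm $2\rho\sin(\theta/2)$ and carry the measure $c\rho^{m-1}\sin^{m-2}\theta\,d\theta$. Averaging over $\rho$ shows that the mean measure has density at most $C|y|^{-k-1}$.

If $\partial D$ meets $B(y,t)$ with $t<|y|/10$, then it has measure at least $ct^{m-1}$ in $B(y,2t)$. The probability of this event is therefore at most $C(t/|y|)^{k+1}$. Similarly, $\Pi$ meets $B(y,t)$ with probability at most $C(t/|y|)^k$. Covering $S$ and $S'$ by small balls, as in the definition of Hausdorff measure, completes the proof. ∎
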